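\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\cW}{\mathcal W}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\hh}{\mathfrak h}
\newcommand{\sM}{\mathsf M}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\CR}{\operatorname{CR}}
\newcommand{\fp}{\operatorname{f.p.}}
\newcommand{\eps}{\varepsilon}

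\title{The spin field of the critical Ising model on random triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the scaling limit of the spins of critical Ising triangulations. In the disk, the volumes and magnetizations enclosed by all the nested interfaces converge jointly. The limit is described by the field $\Phi=\sigma e^{\alpha\phi}$ predicted by David and by Distler and Kawai, where $\sigma$ is the Ising magnetization field, $\phi$ is an independent $\sqrt3$-quantum disk and $\alpha=5/(2\sqrt3)$. We construct $\Phi$ and compute the joint law of its total mass and the quantum area in terms of Airy functions. On the sphere with $n$ vertices, the magnetization divided by $n^{5/6}$ converges to an explicit non-Gaussian law. As a consequence, the integrated correlation functions of any number of spins in Liouville theory coupled to the Ising conformal field theory agree with those of the two-matrix model.
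\end{abstract}

\section{Introduction}

Since the 1980s, the Ising model coupled to two-dimensional gravity has had two descriptions. In the first, the spins live on a random planar map. Boulatov and Kazakov \cite{BoK} solved this model by matrix integrals, and its critical behaviour is governed by the $(3,4)$ string equation \cite{BDKS}. In the second (\cite{KPZ}, \cite{Dav}, \cite{DK}), the geometry is a Liouville field $\phi$, the matter is an independent conformal field theory, and the spin is represented by the \emph{dressed} field $\sigma e^{\alpha\phi}$; see \cite{RV} for a probabilistic account. The two descriptions give the same exponents. To compare them further, one must integrate products of Liouville and Ising correlation functions over the positions of the points. To our knowledge, this has been done in physics only for three and four points (\cite{GL}, \cite{BZ}, \cite{BDM}, \cite{Bel}).

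More recently, both sides have been developed rigorously. For Ising triangulations, Albenque, M\'enard and Schaeffer \cite{AMS} constructed the local limit, and Albenque and M\'enard \cite{AM} studied the spin clusters. Chen and Turunen (\cite{CT20}, \cite{CT21}) and Turunen \cite{Tur} analysed the Dobrushin interface by peeling, and \cite{Tur} shows that its length has the limit law expected from Liouville quantum gravity. For the related $O(n)$ model, the limits of the loop lengths and of the volume were found in \cite{CCM} and \cite{ADH}. Duits, Hayford and Lee \cite{DHL} treated the critical partition function of the two-matrix model. The preprints \cite{OAI} establish the limits of the measure, the metric and the loops of Fortuin--Kasteleyn maps. All these results concern the geometry, the interfaces or the partition function.

This work is about the spins themselves. We construct the dressed field, show that it is their scaling limit, and solve it exactly. The main observation is that the total mass of the dressed field is the limit of a \emph{signed} martingale of the branching process of boundary lengths, the same process that describes the peeling of the triangulation.

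\subsection{Definition of the model}

\paragraph{Ising triangulations.}
Maps are planar and rooted, and may have loops and multiple edges. Each vertex carries a spin $\pm1$. A map with $e$ edges, $m$ of which are monochromatic, has weight $\nu^mt^e$. We work throughout at the critical point \cite{AMS}
\[
\nu=1+\frac1{\sqrt7},\qquad t^3=\frac{25\sqrt7-55}{864}.
\]
Let $V$ be the number of vertices and $M$ the sum of the spins. We write $\PP_n$ for the law proportional to the weight on triangulations of the sphere with $n$ vertices. We write $\QQ_\ell$ for the law proportional to the weight on finite triangulations with a boundary of length $\ell$ whose boundary spins are all $+$. The boundary is not required to be simple, and $\QQ_0$ is carried by the map with one vertex and no edge.

\paragraph{Interfaces.}
Under $\QQ_\ell$, the bichromatic triangles form closed chains, called interfaces. An interface $\cI$ encloses a triangulation with a monochromatic boundary. We denote its perimeter, number of vertices and magnetization by $|\cI|$, $V(\cI)$ and $M(\cI)$. Let $\cI_0$ stand for the whole triangulation, and let $\cI_1,\cI_2,\dots$ be the interfaces in decreasing order of perimeter.

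\paragraph{The dressed spin field.}
Let $\gamma=\sqrt3$, $Q=\frac2\gamma+\frac\gamma2$ and $\alpha=\frac56\gamma$, so that
\begin{equation}\label{eq:kpz}
2+\alpha^2/2-\alpha Q=1/8 .
\end{equation}
Let $(\D,\phi)$ be a $\gamma$-quantum disk of boundary length $1$, and let $\mu^\beta=\lim_{\eps\to0}\eps^{\beta^2/2}e^{\beta\phi_\eps}d^2z$. Thus $\mu^\gamma$ is the quantum area. Let $\sigma$ be an independent critical Ising magnetization field with $+$ boundary condition \cite{CGN}. We will see in Section~\ref{sec:field} that $\sigma$ can almost surely be integrated against $\mu^\alpha$. For a Borel set $B$ we put
\[
\Phi(B)=\sigma(\one_B\,\mu^\alpha).
\]
By \eqref{eq:kpz}, the law of $\Phi$ is unaffected by a change of embedding. We write $A=\mu^\gamma(\D)$ and $\Phi=\Phi(\D)$. Their means $\mathsf a$ and $\mathsf m$ are finite and positive. The same definition applies to the unit-area quantum sphere with the full-plane field $\sigma$, and we call the total mass $\Phi_{\rm sph}$.

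The field $\sigma$ comes with its interfaces, a nested CLE$_3$ \cite{CGS}. Let $\cL_0=\partial\D$, and let $\cL_1,\cL_2,\dots$ be the loops in decreasing order of quantum length $|\cL_j|$. Let $A(\cL)$ be the area inside $\cL$. Let $\Phi(\cL)$ be the limit in probability of $\Phi(C_n)$, where $C_n$ is the union of the closed dyadic squares of side $2^{-n}$ inside $\cL$.

\subsection{Main results}

Set $b=\frac{\sqrt7-1}3$, $a_0=\frac{15}{16}b^2$ and $m_0=\frac{15}{16}\frac{\Gamma(2/3)}{\Gamma(1/3)}b^{5/3}$.

\begin{theorem}[Scaling limit of the spins]\label{thm:disk}
Under $\QQ_\ell$, as $\ell\to\infty$,
\[
\Big(\frac{|\cI_j|}{\ell},\frac{V(\cI_j)}{a_0\ell^2},\frac{M(\cI_j)}{m_0\ell^{5/3}}\Big)_{j\ge0}
\longrightarrow
\Big(|\cL_j|,\frac{A(\cL_j)}{\mathsf a},\frac{\Phi(\cL_j)}{\mathsf m}\Big)_{j\ge0}
\]
in the sense of finite-dimensional distributions, jointly with the nesting relations.
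\end{theorem}

The limit is exactly solvable. Let $\vartheta=-\Ai'(0)/\Ai(0)=3^{1/3}\Gamma(2/3)/\Gamma(1/3)$, and put $\hat A=A/\mathsf a$ and $\hat\Phi=\vartheta\Phi/\mathsf m$.

\begin{theorem}[Exact law in the disk]\label{thm:exact}
Let $\Lambda>0$ and $h\in i\R$. Let $(s,r)$ be the solution with $s>0$ of
\begin{equation}\label{eq:state}
\Lambda=\frac{s^3}3+\frac{r^2}2,\qquad h=rs .
\end{equation}
Then
\[
\E\big[e^{-\Lambda\hat A+h\hat\Phi}\big]=\Psi(s,r):=e^r\,\frac{(1-r)\Ai(s)-s\Ai'(s)}{\Ai(0)} .
\]
The identity extends analytically to complex $h$ near $0$.
\end{theorem}

The system \eqref{eq:state} is the planar $(3,4)$ string equation at the critical temperature. In other words, it is the critical equation of state of Boulatov and Kazakov, with cosmological constant $\Lambda$ and magnetic field $h$.

\begin{theorem}[The sphere]\label{thm:sphere}
There is a unique law of a real random variable $\sM$ such that
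\[
\E[e^{h\sM}]=\Gamma(2/3)\sum_{k\ge0}\frac{(h^2/2)^k}{k!\,\Gamma\big(\frac{2k+2}3\big)} .
\]
Under $\PP_n$, the variable $n^{-5/6}M$ converges in distribution to $(5/432)^{1/6}\,\sM$. Moreover, $\Phi_{\rm sph}$ has the law of $\mathsf c\,\sM$, where $\mathsf c=3^{-1/3}\vartheta^{-1}\mathsf m\,\mathsf a^{-5/6}$.
\end{theorem}

Let $\langle\cdot\rangle_\Lambda$ be the Liouville correlation functions on the sphere \cite{DKRV}, with the vertex operators normalized as the densities of the measures $\mu^\beta$. Let $\langle\sigma_{z_1}\cdots\sigma_{z_n}\rangle_\C$ be the Ising spin correlations, normalized by $\langle\sigma_0\sigma_1\rangle_\C=1$. Write $\mathcal O=e^{\gamma\phi(0)}e^{\gamma\phi(1)}e^{\gamma\phi(\infty)}$.

\begin{corollary}[All spin correlation numbers]\label{cor:numbers}
For every $k\ge1$,
\[
\int_{\C^{2k}}\langle\sigma_{z_1}\cdots\sigma_{z_{2k}}\rangle_\C\,
\frac{\big\langle\mathcal O\prod_je^{\alpha\phi(z_j)}\big\rangle_\Lambda}{\langle\mathcal O\rangle_\Lambda}\prod_jd^2z_j
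=(2k-1)!!\;\mathsf c^{2k}\Lambda^{-5k/3}\,\frac{\Gamma\big(\frac{5k+2}3\big)}{\Gamma\big(\frac{2k+2}3\big)} .
\]
\end{corollary}

Up to the normalization of $h$ and a common factor, the right-hand sides are the $h$-derivatives of $\partial_\Lambda s$ at $h=0$; see \eqref{eq:lagrange}. This is the prediction of the matrix model, in which $s$ is proportional to the second $\Lambda$-derivative of the free energy.

Theorem~\ref{thm:disk} also covers Dobrushin boundary conditions. Consider the Boltzmann triangulation whose boundary corners carry $p$ spins $+$ followed by $q$ spins $-$. Let $\eta$ be the number of triangles on the interface that joins the two bichromatic boundary edges, and let $M_+$ and $M_-$ be the magnetizations on its two sides.

\begin{corollary}\label{cor:dob}
If $p\to\infty$ and $q/p\to\lambda\in(0,\infty)$, then in distribution
\[
\Big(\frac\eta{2p},\frac{M_+}{m_0p^{5/3}},\frac{M_-}{m_0p^{5/3}}\Big)\longrightarrow
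\Big(\tau,\ (1+\tau)^{5/3}\frac{\Phi}{\mathsf m},\ -(\lambda+\tau)^{5/3}\frac{\Phi'}{\mathsf m}\Big).
\]
Here $\tau,\Phi,\Phi'$ are independent, $\Phi'$ is a copy of $\Phi$, and $\tau>0$ has density proportional to $(1+x)^{-7/3}(\lambda+x)^{-7/3}$.
\end{corollary}

\begin{remark}
The law of $\tau$ is the one obtained in \cite{Tur} for simple boundaries, which we do not treat here. In Theorem~\ref{thm:disk}, the spin field is tested against the regions enclosed by the interfaces, so that no embedding of the map is needed. We do not prove the convergence of a conformal embedding or of graph distances.
\end{remark}

The proofs have three parts. First, we compute the mean magnetization under $\QQ_\ell$ exactly. It defines a signed martingale of the peeling process, which is bounded in $L^{3/2}$. Second, we cut the quantum disk along the CLE exploration of Miller, Sheffield and Werner \cite{MSW22}. We show that $\Phi$ is the signed sum of the contributions of the pieces, using the recent reconstruction of $\sigma$ from its interfaces by Cahen, Garban and Sep\'ulveda \cite{CGS}. The discrete and continuous models then satisfy asymptotically the same recursion, and the contraction method \cite{NR} identifies the limit. Third, we check that the spectral curve of the $(3,4)$ model solves this recursion. Weights that depend on the nesting of loops were used before in \cite{BBD} and \cite{HL}; the spin corresponds to the weight $-1$.

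\paragraph{Outline.}
Section~\ref{sec:combi} contains the combinatorics, and Section~\ref{sec:peeling} studies the perimeter processes. Section~\ref{sec:field} constructs the dressed field and proves its decomposition. Section~\ref{sec:exact} computes its law on the disk and on the sphere. Section~\ref{sec:limits} proves the scaling limits. The letters $c$ and $C$ denote positive constants that may change from line to line.

\section{Combinatorics of the model}\label{sec:combi}

\subsection{Decomposition at the root edge}

Let $W_\ell$ be $(2t)^\ell$ times the total weight of the triangulations in the support of $\QQ_\ell$, and let $\omega=(4\nu t^3)^{-1}$. For $\ell\ge1$, there are three possibilities behind the root edge (\cite{BBG}, \cite{Budd}).
\begin{itemize}
\item There is a monochromatic triangle. Removing it leaves one hole, of perimeter $\ell+1$.
\item The edge is a bridge. Removing it leaves two holes, whose perimeters add up to $\ell-2$.
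\item There is a bichromatic triangle, and we remove its whole interface. The interface has $k\ge1$ triangles whose monochromatic side faces outwards and $j\ge0$ whose monochromatic side faces inwards, in one of $\binom{k+j-1}j$ orders. It leaves an outer hole of perimeter $\ell+k-2$ and an inner hole of perimeter $j$, with the opposite boundary spin.
\end{itemize}
This gives
\begin{equation}\label{eq:tutte}
\omega W_\ell=\frac{\nu\omega}2W_{\ell+1}+\sum_{i+j=\ell-2}W_iW_j+\sum_{k\ge1,\,j\ge0}\binom{k+j-1}j2^{-k-j}\,W_jW_{\ell+k-2}.
\end{equation}
Dividing by $\omega W_\ell$ gives the law of one \emph{peeling step}. Given the step, the holes are filled with independent Boltzmann triangulations. If the steps are iterated, every vertex appears exactly once as a hole of perimeter $0$.

The \emph{main hole} of a step is the only hole in the first case, the larger one in the second, and the outer one in the third. Its perimeter is denoted by $\ell'$. The other one is the \emph{side hole}. It has perimeter $\ell''$ and relative sign $\varsigma$, which is $-1$ in the third case and $+1$ in the second. Terms involving the side hole are zero in the first case.

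\subsection{Rational parametrization}

Let $\cW(\zeta)=\sum_{\ell\ge0}W_\ell\zeta^{-\ell-1}$ and $U(\zeta)=\omega(\zeta-\nu\zeta^2/2)$. Put $\zeta=1+bX$, and let $w=w(X)$ be the root of
\[
P(w)=w^3+Xw^2-X
\]
that tends to $1$ as $X\to\infty$.

\begin{lemma}\label{lem:param}
We have
\[
\cW=\frac4{5b}(1-2X+2Xw),\qquad U=\frac4{5b}(3-2X-2X^2).
\]
As a function of $\zeta$, the root $w$ is holomorphic outside a segment contained in $(-1,1]$. It is a power series in $X^{1/3}$ near $X=0$, with $w\sim X^{1/3}$.
\end{lemma}

\begin{proof}
Let $Z_0(u)$ be the generating series of triangulations with a simple $+$ boundary, including the single edge. Cutting at the pinch points of the boundary gives $\zeta\cW=1+Z_0(u)$ with $u=2t\cW$. The series $Z_0$ is parametrized at criticality in \cite[Section 2.4]{Tur}. After substituting $H=1-w$, that parametrization reads
\[
u=\frac{8t}{5b}\Big(1-\frac{2w^3}{1+w}\Big),\qquad
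1+Z_0(u)=\frac45\Big(\frac1b+\frac{w^3}{1-w^2}\Big)\Big(1-\frac{2w^3}{1+w}\Big).
\]
Hence $X=w^3/(1-w^2)$, and the formula for $\cW$ follows. The formula for $U$ is a substitution.

The critical points of $w\mapsto X$ are $0$ and $\pm\sqrt3$, with real critical values. As $w$ increases from $0$ to $\sqrt3$, the point $X$ goes from $0$ to $-3\sqrt3/2$ through $\infty$. So $w$ is holomorphic for $X\notin[-3\sqrt3/2,0]$. Finally, $1-3\sqrt3\,b/2>-1$.
\end{proof}

\subsection{Insertion of a vertex or a spin}

Define two sequences $f_+$ and $f_-$ by $G_\pm(\zeta)=\sum_{\ell\ge0}W_\ell f_\pm(\ell)\zeta^{-\ell-1}$, where
\[
G_+=\frac2{bP'(w)},\qquad G_-=wG_+ .
\]

\begin{lemma}\label{lem:harm}
We have $f_\pm(0)=1$. For a peeling step from perimeter $\ell\ge1$,
\[
f_+(\ell)=\E[f_+(\ell')+f_+(\ell'')],\qquad f_-(\ell)=\E[f_-(\ell')+\varsigma f_-(\ell'')].
\]
\end{lemma}

\begin{proof}
The first claim holds because $G_\pm\sim1/\zeta$ at infinity. Denote by a bar the substitution $\zeta\mapsto2-\zeta$, that is, $X\mapsto-X$. Put $\mathcal Y=2\cW+\bar\cW-U$. We have
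\[
(2-\zeta)^{-j-1}=\sum_{k\ge1}\binom{k+j-1}j2^{-k-j}\zeta^{k-1}.
\]
In view of \eqref{eq:tutte}, the two identities therefore say that $G_\pm\mathcal Y\pm\bar G_\pm\cW$ has no negative Fourier modes on the unit circle. The products are legitimate, since $\cW$ and $\bar\cW$ have absolutely summable coefficients, while $G_\pm$ and $\bar G_\pm$ are $O(|1-\zeta|^{-2/3})$.

The roots of $P$ are $w_0=w(X)$, $w_2=-w(-X)$ and $w_1=-X-w_0-w_2$. Lemma~\ref{lem:param} gives
\[
\mathcal Y=\frac{8X}{5b}(w_0-w_1),\quad \bar{\mathcal Y}=\frac{8X}{5b}(w_2-w_1),\quad
\bar G_+=\frac2{bP'(w_2)},\quad\bar G_-=-w_2\bar G_+ .
\]
Since $P'(w_i)=\prod_{j\ne i}(w_i-w_j)$, we obtain
\[
G_+\mathcal Y+\bar G_+\bar{\mathcal Y}=0,\qquad G_-\mathcal Y-\bar G_-\bar{\mathcal Y}=\frac{16X}{5b^2}.
\]
Thus $G_\pm\mathcal Y\pm\bar G_\pm\cW$ is a polynomial plus $\mp\bar G_\pm(2\bar\cW-\bar U)$. This function is holomorphic in the unit disk and is $O(|1-\zeta|^{-2/3})$, so it has no negative modes.
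\end{proof}

At $\zeta=1$, the leading singular terms of $\cW$, $G_+$ and $G_-$ are $\frac8{5b}X^{4/3}$, $\frac2{3b}X^{-2/3}$ and $\frac2{3b}X^{-1/3}$. The transfer theorem \cite{FS} gives
\begin{equation}\label{eq:asympt}
W_\ell\sim\frac{8\,b^{-7/3}}{5\,\Gamma(-4/3)}\,\ell^{-7/3},\qquad f_+(\ell)\sim a_0\ell^2,\qquad f_-(\ell)\sim m_0\ell^{5/3},
\end{equation}
each with a complete asymptotic expansion in powers of $\ell^{-1/3}$.

We also need the asymptotics in the volume. They are given for simple boundaries in \cite[Theorem 6]{AMS}. A boundary of fixed length $\ell\ge1$ splits into simple components in finitely many ways, and therefore
\begin{equation}\label{eq:tail}
\QQ_\ell(V=n)\sim\kappa_\ell\,n^{-7/3}\quad(n\to\infty),\qquad\kappa_\ell>0 .
\end{equation}

\section{Asymptotic properties of the perimeter processes}\label{sec:peeling}

\subsection{One peeling step}

The limit of the law of $(\ell'/\ell,\ell''/\ell,\varsigma)$ will be the following measure on triples $(y,x,\varsigma)$:
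\[
\Pi(F)=2\int_0^{1/2}\frac{F(1-x,x,1)}{x^{7/3}(1-x)^{7/3}}\,dx+\int_0^\infty\frac{F(1+x,x,-1)}{x^{7/3}(1+x)^{7/3}}\,dx .
\]
Write $\fp$ for the Hadamard finite part at $x=0$, and set
\[
Lf=\fp\Pi\big(f(y)-f(1)\big)=\Pi\big(f(y)-f(1)-f'(1)(y-1)\big)+d\,f'(1),\qquad d=\fp\Pi(y-1).
\]
Finite parts of powers are Beta functions. By the reflection formula,
\begin{equation}\label{eq:fpzero}
\fp\Pi(1)=B(-\tfrac43,-\tfrac43)+B(-\tfrac43,\tfrac{11}3)=0 .
\end{equation}
For $\frac43<\theta<\frac{11}3$, the same computation gives
\begin{align*}
\kappa(\theta):=L(y^\theta)+\Pi(x^\theta)
&=2B(\theta-\tfrac43,-\tfrac43)+B(-\tfrac43,\tfrac{11}3-\theta)+B(\theta-\tfrac43,\tfrac{11}3-\theta)\\
&=\tfrac{\sqrt3}\pi\,\Gamma(-\tfrac43)\Gamma(\theta-\tfrac43)\Gamma(\tfrac{11}3-\theta)\big(\tfrac12-\cos\pi(\theta-\tfrac13)\big).
\end{align*}
In particular, $\kappa(2)=0$ and $\kappa(5/2)<0$. Let $c_*=\omega^{-1}\lim\ell^{7/3}W_\ell$, and let $J=1+|\ell'-\ell|+\ell''$ be the size of a step.

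\begin{lemma}\label{lem:step}
For all $\ell,x\ge1$,
\begin{equation}\label{eq:Jtail}
\PP(J\ge x)\le Cx^{-4/3}(1+x/\ell)^{-7/3}.
\end{equation}
As $\ell\to\infty$, the law of $(\ell'/\ell,\ell''/\ell,\varsigma)$ multiplied by $\ell^{4/3}/c_*$ converges to $\Pi$ away from $x=0$, and its $x^\theta$-moments converge for $\frac43<\theta<\frac{11}3$. If $f\in C^2(0,\infty)$ and $f''(y)=O(y)$ at infinity, then
\[
c_*^{-1}\ell^{4/3}\,\E[f(\ell'/\ell)-f(1)]\longrightarrow Lf .
\]
\end{lemma}

\begin{proof}
The numbers $\binom{k+j-1}j2^{-k-j}$, $j\ge0$, are the law of a sum of $k$ geometric variables of mean one. So $j/k$ is exponentially concentrated at $1$. With \eqref{eq:tutte} and \eqref{eq:asympt}, this gives \eqref{eq:Jtail} and the convergence to $\Pi$. The bound \eqref{eq:Jtail} gives the uniform integrability needed for the moments and for the Taylor remainder $f(y)-f(1)-f'(1)(y-1)$.

It remains to show that $d_\ell=c_*^{-1}\ell^{1/3}\E[\ell'-\ell]$ tends to $d$. By \eqref{eq:asympt}, $f_+=\tilde f+O(1)$, where $\tilde f(x)=a_0x^2+\sum_{j=1}^5c_jx^{2-j/3}$. The second derivative of $y\mapsto\tilde f(\ell y)/\tilde f(\ell)$ tends to $2$ uniformly on $[1/3,\infty)$, and its first derivative at $1$ tends to $2$. Multiply the first identity of Lemma~\ref{lem:harm} by $\ell^{4/3}/(c_*\tilde f(\ell))$. This gives
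\[
0=\Pi\big((y-1)^2+x^2\big)+(2+o(1))\,d_\ell+o(1).
\]
The equation $\kappa(2)=0$ reads $0=\Pi((y-1)^2+x^2)+2d$. Hence $d_\ell\to d$.
\end{proof}

\subsection{Two martingales}

Peel the holes of positive perimeter one at a time, in any order. After $n$ steps, let $\ell_i$ and $\varsigma_i$ be the perimeters and boundary spins of the holes, including those of perimeter $0$. By Lemma~\ref{lem:harm},
\[
S_n^+=\sum_if_+(\ell_i)\qquad\text{and}\qquad S_n^-=\sum_i\varsigma_if_-(\ell_i)
\]
are martingales. At the end of the exploration they are equal to $V$ and $M$.

\begin{lemma}\label{lem:mom}
We have $\QQ_\ell[V]=f_+(\ell)$ and $\QQ_\ell[M]=f_-(\ell)$. If step $n+1$ peels a hole of perimeter $\ell$, then, conditionally on the past,
\begin{equation}\label{eq:incr}
\begin{aligned}
\E\big[(S^+_{n+1})^r-(S^+_n)^r\big]&\le C\ell^{2r-4/3},&&r\in\{\tfrac54,\tfrac32\},\\
\E\,|S^-_{n+1}-S^-_n|^r&\le C\ell^{5r/3-4/3},&&r\in\{\tfrac32,2\}.
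\end{aligned}
\end{equation}
Moreover, $\QQ_\ell[V^{5/4}+|M|^{3/2}]\le C(1+\ell)^{5/2}$.
\end{lemma}

\begin{proof}
Start from perimeter $\ell_0$. The map has at most $3V$ edges, so the number $N$ of steps is at most $3V$. It has finite mean by \eqref{eq:tail}. Let $R_n=\sum_i\ell_i^{5/2}$. Since $\kappa(5/2)<0$, Lemma~\ref{lem:step} shows that a step at perimeter $\ell$ increases $R_n$ by at most $C-c\,\ell^{7/6}$ on average. Hence
\begin{equation}\label{eq:green1}
\sup_n\E R_n+\E\sum_{\rm steps}\ell^{7/6}\le C\big(\ell_0^{5/2}+\E V\big).
\end{equation}
For every $K$ we have $\sum_i\ell_i^2\le6KV\one_{N>n}+K^{-1/2}R_n$. Therefore
\begin{equation}\label{eq:rest}
\E\sum_i\ell_i^2\longrightarrow0\qquad(n\to\infty).
\end{equation}
So $S_n^+\to V$ and $S_n^-\to M$ in $L^1$, which identifies the means. In particular, $f_+(\ell)\ge c(1+\ell)^2$.

By \eqref{eq:asympt}, the increments $\Delta^\pm$ of $S^\pm$ satisfy
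\[
|\Delta^+|\le C(J\ell+J^2),\qquad|\Delta^-|\le C(J\ell^{2/3}+J^{5/3}).
\]
By \eqref{eq:Jtail}, $\E J^\theta\le C\ell^{\theta-4/3}$ for $\frac43<\theta<\frac{11}3$. This proves the second bound in \eqref{eq:incr}. For the first, use
\[
(S+\Delta)^r-S^r-rS^{r-1}\Delta\le C\min(S^{r-2}\Delta^2,|\Delta|^r)
\]
with $S=S^+_n\ge c\ell^2$. Take the first term of the minimum when $J\le\ell$ and the second when $J>\ell$.

Finally, apply \eqref{eq:incr} with $r=\frac54$ to $S^+$. Apply it with $r=\frac32$ to $S^-$, together with Burkholder's inequality. In both cases the exponent is $\frac76$, and \eqref{eq:green1} concludes.
\end{proof}

\subsection{One generation}

Start from perimeter $\ell$ and keep peeling the main hole until its perimeter is less than $\ell/2$. The holes present at that time are the \emph{children} of the initial hole. Let $(\ell_i,\varsigma_i)_{i\ge1}$ be their perimeters and relative signs, in decreasing order of perimeter.

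In the continuum, let $Y$ be the positive self-similar Markov process started from $1$ whose generator is $f\mapsto z^{-4/3}L(f(z\,\cdot))$. Let $T$ be the first time at which $Y<1/2$. Its children $(\xi_i,\varsigma_i)_{i\ge1}$, in decreasing order, are the sizes of the upward jumps in $[0,T]$ with sign $-1$, the sizes of the downward jumps in $[0,T]$ with sign $+1$, and $Y_T$ with sign $+1$.

\begin{lemma}\label{lem:gen}
Almost surely $T<\infty$ and $\sum_i\xi_i^{5/3}<\infty$. Moreover,
\[
\varrho:=\E\sum_i\xi_i^{5/2}<1 .
\]
As $\ell\to\infty$, $(\ell_i/\ell,\varsigma_i)_i\to(\xi_i,\varsigma_i)_i$ in finite-dimensional distributions. The sum
\begin{equation}\label{eq:small}
\sum_{i:\ \ell_i\le\eps\ell}\Big(\frac{1+\ell_i}\ell\Big)^{5/3}
\end{equation}
tends to $0$ in probability as $\ell\to\infty$ and then $\eps\to0$.
\end{lemma}

\begin{proof}
The process $Y_u^{5/2}+\sum_{v\le u}|\Delta Y_v|^{5/2}-\kappa(5/2)\int_0^uY_v^{7/6}dv$ is a positive local martingale. Since $\kappa(5/2)<0$, this gives $\E T<\infty$ and $\varrho<1$. Before time $T$, the jumps have intensity at most $Cx^{-7/3}dx$, so $\sum\xi_i^{5/3}<\infty$.

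Lemma~\ref{lem:step} is the convergence of the generators. It implies that the rescaled perimeter of the main hole converges to $Y$ in the Skorokhod topology, on the time scale $\ell^{4/3}/c_*$; see \cite{BK}. The first passage below $1/2$ is almost surely a continuous functional of $Y$, which has unbounded variation. A macroscopic side hole corresponds to a jump of asymptotically the same size, and its sign is determined by the direction of the jump. This proves the convergence of the children.

By \eqref{eq:Jtail}, each step contributes at most $C(\eps\ell)^{1/3}\ell^{-5/3}$ to \eqref{eq:small} on average. The number of steps divided by $\ell^{4/3}$ is tight, which proves the last claim.
\end{proof}

\section{The dressed spin field}\label{sec:field}

\subsection{Results from the continuum theory}

We use the following four inputs.

\paragraph{(I1) Spin correlations (\cite{CHI}, \cite{CGN}, \cite{New}).}
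The moments of $\sigma$ in a simply connected domain $D$, or in $\C$, are the integrals of nonnegative functions $\langle\sigma_{z_1}\cdots\sigma_{z_n}\rangle_D$. These are continuous off the diagonals and conformally covariant with exponent $1/8$ at each point. We have $\langle\sigma_z\rangle_D=2^{1/4}\CR(z,D)^{-1/8}$, where $\CR$ is the conformal radius. On compact sets, $\langle\sigma_z\sigma_{z'}\rangle_D\le C|z-z'|^{-1/4}$. The correlations decrease with the domain, and those of $R\D$ tend to those of $\C$ as $R\to\infty$. By Newman's Gaussian inequality, they are bounded by the sum over pairings of products of two-point functions, with one additional one-point function when $n$ is odd.

\paragraph{(I2) Reconstruction from the interfaces \cite{CGS}.}
In a Jordan domain, $\sigma$ is a measurable function of the nested CLE$_3$ \cite[Theorem 1.1]{CGS}. The reconstruction given in the proof of that theorem is local. Take a grid of mesh $\delta$, and remove the grid and all the loops that meet it. Let $O_\delta(z)$ be the remaining component that contains $z$, and let $\varsigma_\delta(z)$ be its boundary spin. Then, for $f$ smooth and compactly supported,
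\[
\sigma(f)=\lim_{\delta\to0}\ 2^{1/4}\!\int f(z)\,\varsigma_\delta(z)\CR(z,O_\delta(z))^{-1/8}d^2z\qquad\text{in probability.}
\]

\paragraph{(I3) Quantum disks (\cite{DMS}, \cite{AHS}, \cite{ARS}).}
The field can be embedded as $\phi=h^0+\hh$, where $h^0$ is a Dirichlet Gaussian free field and $\hh$ is an independent harmonic function. The disk of boundary length $\ell$ is obtained by adding $\frac2\gamma\log\ell$, which multiplies $\mu^\gamma$ by $\ell^2$ and $\mu^\alpha$ by $\ell^{5/3}$. The area $A$ has an inverse gamma law of shape $4/3$. The law of the unit disk weighted by $A$ is that of
\begin{equation}\label{eq:pointed}
h^{\rm f}-\gamma\log|z|-\tfrac2\gamma\log\mathsf L\qquad\text{weighted by }\mathsf L^{1/3}.
\end{equation}
Here $h^{\rm f}$ is the free-boundary field on $\D$ with mean zero on the circle, and $\mathsf L$ is its boundary length, which has all negative moments. The chaos measures transform covariantly under all conformal maps simultaneously \cite{SW}.

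\paragraph{(I4) Exploration of CLE$_3$ on a quantum disk (\cite{MSW17}, \cite{MSW22}).}
Run the CLE percolation exploration from a typical boundary point, and at each splitting continue in the component of larger boundary length. By \cite[Theorems 1.1, 1.2 and Section 5]{MSW22}, that boundary length is the process $Y$, up to a linear time change. (The finite part in $L$ expresses that $Y$ is locally absolutely continuous with respect to a strictly stable process.) Upward jumps correspond to the discovery of loops and downward jumps to splittings.

At time $T$ we thus have holes $H_i$ with boundary lengths $\xi_i$ and boundary spins $\varsigma_i$. Given $(\xi_i,\varsigma_i)_i$, they are independent quantum disks. Let $\cF$ be generated by $\phi$ and by the exploration up to time $T$. Given $\cF$, the $H_i$ are Jordan domains that contain independent nested CLE$_3$'s. The set $K=\D\setminus\bigcup_iH_i$ is contained in the union $K^*$ of all the loops and of the branches of the exploration towards rational points. This set is independent of $\phi$. It is a countable union of curves of SLE$_3$ or SLE$_{16/3}$ type, so its Hausdorff dimension is $5/3$ \cite{Bef}.

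\subsection{Construction and moments}

For a positive measure $\rho$ on $D$, put
\[
\|\rho\|_D^2=\iint\langle\sigma_z\sigma_{z'}\rangle_D\,\rho(dz)\rho(dz').
\]
This norm is monotone and subadditive. Suppose that it is finite. If $\rho$ has compact support, then its mollifications $\rho_\eps$ form a Cauchy family for this norm, by dominated convergence. So $\sigma(\rho_\eps)$ converges in $L^2$, and we call the limit $\sigma(\rho)$. For general $\rho$, we exhaust $D$ by compact sets. The Gaussian inequality allows us to pass to the limit in all moments:
\begin{equation}\label{eq:quenched}
\E[\sigma(\rho)^n]=\int\langle\sigma_{z_1}\cdots\sigma_{z_n}\rangle_D\prod_j\rho(dz_j),\qquad
\E[\sigma(\rho)^{2k}]\le(2k-1)!!\,\|\rho\|_D^{2k}.
\end{equation}
We apply this conditionally on $\phi$, with $\rho=\one_B\mu^\alpha$. By \eqref{eq:kpz} and (I1), the conditional moments are invariant under changes of coordinates, and they determine the conditional law.

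\begin{lemma}\label{lem:square}
For the field $h^0$, and for dyadic squares $B$ of side $\delta$ in a fixed compact subset of $\D$,
\[
\E\|\one_B\mu^\alpha\|_\D^{3/2}\le C,\qquad\E\|\one_B\mu^\alpha\|_\D\le C\delta^{15/8}.
\]
\end{lemma}

\begin{proof}
Summing over the dyadic subsquares $B'$ of $B$, with side $\delta'$, we have
\[
\|\one_B\mu^\alpha\|^2_\D\le C\sum_{B'}\delta'^{-1/4}\mu^\alpha(B')^2 .
\]
For $r<4/\alpha^2=48/25$, the standard moment bound is $\E\mu^\alpha(B')^r\le C\delta'^{(2+\alpha^2/2)r-\alpha^2r^2/2}$. Take $r=3/2$ and use the subadditivity of $x^{3/4}$. This gives $\E\|\one_B\mu^\alpha\|_\D^{3/2}\le C\sum_{B'}\delta'^{65/32}$, which is finite because $65/32>2$.

For the second bound, consider the disk of radius $2\delta$ around $B$. There $h^0$ is a Dirichlet field plus an independent harmonic function $g$, and $\E e^{\alpha\sup_Bg}\le C\delta^{-\alpha^2/2}$. By scaling and the first bound, the Dirichlet field contributes at most $C\delta^{2+\alpha^2/2-1/8}$.
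\end{proof}

\begin{proposition}\label{prop:moment}
For the unit quantum disk, $\E|\Phi|^{3/2}\le\E\|\mu^\alpha\|_\D^{3/2}<\infty$.
\end{proposition}

\begin{proof}
The first inequality is Jensen's. For the second, put
\[
\lambda(z)=e^{\gamma\hh(z)/2}(1-|z|^2)^{7/4},\qquad I_\theta=\int_\D\lambda(z)^\theta\frac{d^2z}{(1-|z|^2)^2}.
\]
These integrals do not depend on the embedding, and $I_2=\E[A\mid\hh]$. Cover $\D$ by M\"obius images $B_j$ of a fixed square, so that slightly larger sets have bounded overlap. By conformal invariance and Lemma~\ref{lem:square}, the conditional $L^{3/2}$ norm of $\|\one_{B_j}\mu^\alpha\|_\D$ given $\hh$ is at most $C\sup_{B_j}\lambda^{5/3}$. Since exponentials of harmonic functions are subharmonic,
\begin{equation}\label{eq:subh}
\sum_j\sup_{B_j}\lambda^\theta\le C_\theta I_\theta .
\end{equation}
Minkowski's inequality now gives $\E\|\mu^\alpha\|_\D^{3/2}\le C\,\E I_{5/3}^{3/2}$.

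By H\"older's inequality, $I_{5/3}^{5/3}\le I_2\,I_{7/6}^{2/3}$. Let $\lambda^{\rm f}$ and $I^{\rm f}_\theta$ be defined from the harmonic part of $h^{\rm f}$. By \eqref{eq:pointed},
\[
\E\big[I_2\,I_{7/6}^{2/3}\big]=\E\big[A\,I_{7/6}^{2/3}\big]=C\,\E\big[\mathsf L^{1/3-7/9}(I_{7/6}^{\rm f})^{2/3}\big].
\]
The harmonic part of $h^{\rm f}$ has variance $-2\log(1-|z|^2)$. So $\E\lambda^{\rm f}(z)^{7/6}=(1-|z|^2)^{49/48}$, and
\begin{equation}\label{eq:I76}
\E I^{\rm f}_{7/6}<\infty .
\end{equation}
Since $\mathsf L$ has all negative moments, H\"older's inequality concludes.
\end{proof}

Thus $\Phi(B)$ is well defined, and $\mathsf m=\E\int\langle\sigma_z\rangle_\D\,\mu^\alpha(dz)$ is finite and positive.

\subsection{Decomposition along the exploration}

The next result is the link with the discrete model. It says that the explored set carries no spin, although that set is not independent of $\sigma$.

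\begin{proposition}\label{prop:dec}
We have
\begin{equation}\label{eq:fixed}
A=\sum_i\xi_i^2A_i,\qquad\Phi=\sum_i\varsigma_i\xi_i^{5/3}\Phi_i,
\end{equation}
where the $i$-th terms are the area and the spin of the hole $H_i$. The pairs $(A_i,\Phi_i)$ are independent copies of $(A,\Phi)$, independent of $(\xi_i,\varsigma_i)_i$.
\end{proposition}

\begin{proof}
The set $K^*$ has zero Lebesgue measure and is independent of $\phi$, so it has no quantum area. This gives the first identity.

Let $\sigma_i$ be the field with $+$ boundary condition built from the loops in $H_i$. Given $\cF$, these fields are independent. For $z$ in a compact subset of $H_i$ and $\delta$ small, the component $O_\delta(z)$ in (I2) is the same for $\D$ and for $H_i$. Hence $\sigma=\varsigma_i\sigma_i$ in $H_i$. Define $\Phi_i=\xi_i^{-5/3}\sigma_i(\mu^\alpha|_{H_i})$. The joint law of the $(A_i,\Phi_i)$ is given by (I4) and conformal invariance. By Proposition~\ref{prop:moment} and Lemma~\ref{lem:gen},
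\begin{equation}\label{eq:dom}
\sum_i\big\|\mu^\alpha|_{H_i}\big\|_{H_i}<\infty\qquad\text{almost surely.}
\end{equation}

Fix a finite union $E$ of half-open dyadic squares with closure in $\D$. All the squares below lie in a compact neighbourhood of $E$. For a dyadic square $B$ of side $2^{-n}$, put $N(B)=n\|\one_B\mu^\alpha\|_\D$. By the Gaussian bound in \eqref{eq:quenched} and the Borel--Cantelli lemma, there is almost surely a finite $\Xi$ such that
\begin{equation}\label{eq:allB}
|\Phi(B)|\le\Xi\,N(B)\qquad\text{for all }B .
\end{equation}

Since $\dim K^*<7/4$, we can cover $K^*\cap\bar E$ by dyadic squares, chosen as a function of $K^*$, with $\sum(\text{side})^{7/4}$ arbitrarily small. We add the eight neighbours of each square. As $15/8>7/4$ and $K^*$ is independent of $\phi$, Lemma~\ref{lem:square} shows that $\sum N(B)$ is then arbitrarily small in probability. The set $K\cap\bar E$ is compact. So, almost surely, for every $\eps>0$ there is a finite family of disjoint dyadic squares such that:
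\begin{itemize}
\item its union $O_\eps$ is a neighbourhood of $K\cap\bar E$;
\item its squares have side at most $\eps$ and lie within distance $\eps$ of $K$;
\item $\sum N(B)\le\eps$.
\end{itemize}
These conditions involve only $K$ and $\phi$, so we can choose the family $\cF$-measurably.

By \eqref{eq:allB}, $\Phi(E\cap O_\eps)\to0$. The set $E\setminus O_\eps$ is a finite union of dyadic squares, each with closure in one hole. Hence
\[
\Phi(E\setminus O_\eps)=\sum_i\varsigma_i\,\sigma_i\big(\one_{H_i\cap E\setminus O_\eps}\mu^\alpha\big).
\]
Given $\cF$, the $L^2$ distance from this sum to $\sum_i\varsigma_i\sigma_i(\one_{H_i\cap E}\mu^\alpha)$ is at most $\sum_i\|\one_{H_i\cap O_\eps}\mu^\alpha\|_{H_i}$. This tends to $0$ by \eqref{eq:dom} and dominated convergence. Therefore
\[
\Phi(E)=\sum_i\varsigma_i\,\sigma_i\big(\one_{H_i\cap E}\,\mu^\alpha\big).
\]
Let $E$ increase to $\D$, and use \eqref{eq:dom} once more.
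\end{proof}

We now iterate the exploration in each hole, which produces a tree of holes. The sum of $(\text{area})^{5/4}$ over generation $n$ has mean $C\varrho^n$, so the largest area in generation $n$ tends to $0$. Hence the interior of every loop $\cL$ is a hole of the tree. The limit defining $\Phi(\cL)$ exists and is the spin of that hole.

\section{Exact solution}\label{sec:exact}

We will use twice the following elementary bound. For $\operatorname{Re}x\le0$ and $y\in i\R$,
\begin{equation}\label{eq:taylor}
|e^{x+y}-1-x-y|\le C\big(|x|^{5/4}+|y|^{3/2}\big).
\end{equation}

\subsection{The disk}

Give $s$ weight $2$ and $r$ weight $3$. The Taylor series of $\Ai$ gives
\begin{equation}\label{eq:expand}
\Psi(s,r)=1+\vartheta rs-\Big(\frac{s^3}3+\frac{r^2}2\Big)+\vartheta\Big(\frac{s^4}4+r^2s\Big)+(\text{terms of weight}\ge9).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
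For $h\in i\R$, the equation $s^3/3+h^2/(2s^2)=\Lambda$ has a unique root $s>0$. Then $r=h/s$ is imaginary and $|r|^2\le2s^3/3$. Put
\[
F_\pm(\ell)=\Psi(s\ell^{2/3},\pm r\ell),\qquad E_\pm(\ell)=\E\big[e^{-\Lambda\ell^2\hat A\pm h\ell^{5/3}\hat\Phi}\big].
\]
We must show that $F_+=E_+$.

\emph{Step 1: $|F_\pm|\le1$.} Let $x=s\ell^{2/3}$ and $a=|r|^2/s^3\le2/3$. Then
\[
\Ai(0)^2|F_\pm|^2=(\Ai(x)-x\Ai'(x))^2+ax^3\Ai(x)^2 .
\]
We have $\Ai''(x)=x\Ai(x)$, and $\Ai'<0<\Ai$ on $\R_+$. So the derivative of the right-hand side is at most $(3a-2)x^2\Ai(x)^2\le0$.

\emph{Step 2: the loop equation.} Let $u=3^{-2/3}s$ and $v=r/3$. Consider the $(3,4)$ spectral curve
\[
x(z)=z^3-3uz+3v,\qquad y(z)=z^4-4uz^2+4vz+2u^2 .
\]
Let $z_0(x)\sim x^{1/3}$ be the inverse branch that is holomorphic outside $3v+(-\infty,-2u^{3/2}]$. Then $y(z_0(x))=x^{4/3}+O(x^{-1/3})$. A Hankel contour around the cut corresponds to a contour $\mathcal C$ from $\infty e^{-i\pi/3}$ to $\infty e^{i\pi/3}$ in the $z$-plane.

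For $\ell>0$, we integrate by parts twice, using $y'=\frac43zx'-4uz+4v$. With Airy's integral, this gives
\begin{align*}
\frac1{2\pi i}\int_{\mathcal C}y\,e^{\ell x}x'\,dz
&=\frac4{3\ell^2}\,\frac1{2\pi i}\int_{\mathcal C}(1-3v\ell+3u\ell z)\,e^{\ell x}dz\\
&=\frac{\ell^{-7/3}F_+(\ell)}{\Gamma(-4/3)} .
\end{align*}
Let $\mathsf W_\pm$ be the distribution $\fp\ell^{-7/3}F_\pm(\ell)/\Gamma(-4/3)$, supported on $[0,\infty)$. It decays exponentially. The Laplace transform of $\fp\ell^{-7/3}/\Gamma(-4/3)$ is $x^{4/3}$, and the remainder $y(z_0(x))-x^{4/3}$ is inverted by its Hankel integral. So $\mathsf W_+$ has Laplace transform $y_0=y(z_0(x))$.

The curve is symmetric under $(z,x,v)\mapsto(-z,-x,-v)$. Hence the reflected distribution $\check{\mathsf W}_-(\ell)=\mathsf W_-(-\ell)$ has Laplace transform $y_2=y(z_2(x))$, where $z_2$ is a second root of $x(z)=x$. Let $z_1$ be the third root and $y_1=y(z_1)$. The power sums of the roots are $p_1=0$, $p_2=6u$ and $p_4=18u^2$. So $y_0+y_1+y_2=0$, and
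\[
y_0^2+y_0y_2+y_2^2=-(y_0y_1+y_0y_2+y_1y_2)
\]
is a polynomial in $x$. Therefore $\mathsf W_+*\mathsf W_++\mathsf W_+*\check{\mathsf W}_-+\check{\mathsf W}_-*\check{\mathsf W}_-$ is supported at $0$. At a point $\ell>0$, this says that
\[
\fp\Pi\big(F_+(\ell y)F_\varsigma(\ell x)\big)=0,
\]
where $(y,x,\varsigma)$ are again the variables of $\Pi$. By \eqref{eq:fpzero}, and since $F_\pm(x)-1=O(x^{5/3})$, this is equivalent to
\begin{equation}\label{eq:loop}
L\big(F_+(\ell\,\cdot)\big)+\Pi\big(F_+(\ell y)(F_\varsigma(\ell x)-1)\big)=0 .
\end{equation}

\emph{Step 3: uniqueness.} Consider the product of $F_+(\ell Y_u)$ and of the factors $F_\varsigma(\ell|\Delta Y|)$ over all jumps up to time $u$, each taken with its sign. By \eqref{eq:loop} and It\^o's formula, it is a local martingale. By Step 1, it is bounded. Stopping it at $T$ gives
\[
F_+(\ell)=\E\prod_iF_{\varsigma_i}(\ell\xi_i).
\]
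The functions $E_\pm$ satisfy the same equation, by Proposition~\ref{prop:dec}. Let $\mathcal D=|F_+-E_+|=|F_--E_-|$. All factors have modulus at most one, so $\mathcal D(\ell)\le\E\sum_i\mathcal D(\ell\xi_i)$.

By \eqref{eq:expand}, \eqref{eq:taylor} and Proposition~\ref{prop:moment}, both $F_+$ and $E_+$ equal $1+\vartheta h\ell^{5/3}-\Lambda\ell^2+O(\ell^{5/2})$ as $\ell\to0$. So $\sup_\ell\mathcal D(\ell)/\ell^{5/2}$ is finite. It is at most $\varrho$ times itself, and hence it is zero.

Finally, $\Psi(s,r)$ is analytic in $h$ near $0$. A finite measure with an analytic characteristic function has exponential moments, which gives the last assertion.
\end{proof}

\subsection{Disks of large area}

Let $\pi_x$ be the conditional law of $\hat\Phi/\hat A^{5/6}$ given $\hat A=x$.

\begin{proposition}\label{prop:large}
The variable $\sM$ of Theorem~\ref{thm:sphere} exists and its law is unique. As $x\to\infty$ outside a Lebesgue null set, $\pi_x$ converges to the law of $3^{-1/3}\sM$.
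\end{proposition}

\begin{proof}
By Theorem~\ref{thm:exact}, $\E[\hat\Phi^ke^{-\Lambda\hat A}]$ is the $k$-th derivative of $\Psi$ at $h=0$. It is a finite combination of powers of $\Lambda$ multiplied by $\Ai((3\Lambda)^{1/3})$ or $\Ai'((3\Lambda)^{1/3})$. So it continues analytically to $|\arg\Lambda|\le3\pi/4$ and decays rapidly there.

Near $\Lambda=0$, the terms of weight $j$ in \eqref{eq:expand} contribute a multiple of $\Lambda^{(j-5k)/6}$. The terms of weight less than $8$ are $1+\vartheta h-\Lambda$, which is a polynomial. We invert the Laplace transform along a Hankel contour and apply Watson's lemma. Up to an error $O(x^{5k/6-5/2})$, the density of $\E[\hat\Phi^k;\hat A\in dx]$ is then the inverse Laplace transform of $\partial_h^kG|_{h=0}$, where $G=\vartheta(s^4/4+r^2s)$.

From \eqref{eq:state} we get $dG=\vartheta(s\,d\Lambda+r\,dh)$, so $\partial_\Lambda^2G=\vartheta\,\partial_\Lambda s$. Apply Lagrange inversion to the equation $s^3/3=\Lambda-h^2/(2s^2)$. This gives
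\begin{equation}\label{eq:lagrange}
\partial_\Lambda s=\sum_{k\ge0}\frac{(-h^2/2)^k}{k!}\,\partial_\Lambda^k(3\Lambda)^{-\frac{2k+2}3}
=\sum_{k\ge0}\frac{(h^2/2)^k}{k!}\,\frac{3^{-\frac{2k+2}3}}{\Gamma(\frac{2k+2}3)}\int_0^\infty e^{-\Lambda x}x^{\frac{5k-1}3}dx .
\end{equation}
Dividing by the case $k=0$, we see that the odd moments of $\pi_x$ tend to $0$. The moment of order $2k$ tends to
\[
3^{-2k/3}\,(2k-1)!!\,\frac{\Gamma(2/3)}{\Gamma(\frac{2k+2}3)} .
\]
These moments grow more slowly than Gaussian moments, so the method of moments concludes.
\end{proof}

\subsection{The quantum sphere}

We identify this limit with the sphere by decomposing the field at the maximum of its radial part, as in \cite{RVtail}.

\begin{proposition}\label{prop:qs}
The variable $\Phi_{\rm sph}$ is well defined and has the law of $\mathsf c\,\sM$.
\end{proposition}

\begin{proof}
In the coordinates $z=e^{-u+i\theta}$, $u>0$, the field \eqref{eq:pointed} is
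\[
B_u-(Q-\gamma)u+h^\perp(u,\theta)-\tfrac2\gamma\log\mathsf L .
\]
Here $B$ is a standard Brownian motion, $h^\perp$ is the independent lateral part, and $\mathsf L$ depends only on the boundary values of $h^\perp$. The maximum of $B_u-(Q-\gamma)u$ is exponential with parameter $2(Q-\gamma)=\gamma/3$.

Let $\mathcal B$ be a two-sided process whose halves are independent Brownian motions with drift $-(Q-\gamma)$, conditioned to stay negative. Condition the maximum to be $m$. By Williams' decomposition, the radial part seen from its maximum is then $m+\mathcal B$, started at the first time that $\mathcal B$ equals $-m$.

Let $(A_m,\Phi_m)$ be the area and the spin of the field without the constants $m$ and $-\frac2\gamma\log\mathsf L$. Let $(A_\infty,\Phi_\infty)$ be those of $\mathcal B$ plus the lateral field on the whole cylinder. The doubly marked quantum sphere is the latter field plus a constant $m$ sampled from $e^{-\gamma m/3}dm$ (\cite{DMS}, \cite{AHS}). Hence $\Phi_{\rm sph}$ has the law of $\Phi_\infty/A_\infty^{5/6}$ weighted by $A_\infty^{1/3}$.

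We claim that $(A_m,\Phi_m,\mathsf L)\to(A_\infty,\Phi_\infty,\mathsf L)$ in law as $m\to\infty$, with $\mathsf L$ independent of the other two variables. Consider first a fixed window around the maximum. Its distance to the boundary tends to infinity. So the harmonic extension of the boundary values tends to $0$ there, and the rest of $h^\perp$ tends to the lateral field of the cylinder. By (I1) and \eqref{eq:quenched}, the conditional moments of the spin in the window converge.

Next, cut the half-cylinder into slabs of unit length. The area of a slab is at most $e^{\gamma\sup\mathcal B}$ times a variable independent of $\mathcal B$. The norm of $\mu^\alpha$ on the slab is at most $e^{\alpha\sup\mathcal B}$ times such a variable. Here the suprema are taken over the slab. These variables have bounded means, by Lemma~\ref{lem:square}, except in the slab that touches the boundary, where they are finite by Proposition~\ref{prop:moment}. Since $\mathcal B$ tends linearly to $-\infty$ in both directions, the slabs outside a large window are negligible. This proves the claim. The same bound shows that $\Phi_\infty$ is well defined.

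We also have $\sup_m\E A_m^{7/12}<\infty$. Away from the boundary slab, this follows from $\E\int e^{\gamma\mathcal B_u}du<\infty$. For the boundary slab, use $\mathcal B\le0$ and the fact that the total area of $h^{\rm f}$ has a moment of order $7/12$. Indeed, by Jensen's inequality, \eqref{eq:subh} and \eqref{eq:I76}, that moment is at most $\E(I_2^{\rm f})^{7/12}\le C\,\E I_{7/6}^{\rm f}<\infty$.

Let $f$ be bounded and continuous. Given the maximum $m$, we have $A=e^{\gamma m}\mathsf L^{-2}A_m$. The substitution $q=xe^{-\gamma m}$ gives
\[
x^{1/3}\,\E\big[\mathsf L^{1/3}f(\Phi/A^{5/6});A>x\big]
=\frac13\int_0^xq^{-2/3}\,\E\big[\mathsf L^{1/3}f(\Phi_m/A_m^{5/6});\mathsf L^{-2}A_m>q\big]\,dq .
\]
By the moment bound, the expectation in the integral is at most $C\min(1,q^{-1/2})$. So the integral converges, as $x\to\infty$, to
\[
\E[\mathsf L^{-1/3}]\;\E\big[A_\infty^{1/3}f(\Phi_\infty/A_\infty^{5/6})\big].
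\]
Thus, for the disk weighted by its area, the law of $\Phi/A^{5/6}$ given $A>x$ tends to that of $\Phi_{\rm sph}$. By Proposition~\ref{prop:large}, it also tends to that of $\mathsf c\,\sM$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:numbers}]
Consider the Liouville probability measure with the insertions $\mathcal O$. Under this measure, the total area $A$ has a gamma law of shape $2/3$ and rate $\Lambda$ \cite{DKRV}. The surface rescaled to unit area is an independent unit-area quantum sphere \cite{AHS17}. By \eqref{eq:quenched}, Tonelli's theorem and Girsanov's theorem, the integral in the statement is the moment of order $2k$ of the total spin. It therefore equals
\[
\E[A^{5k/3}]\;\E[\Phi_{\rm sph}^{2k}]
=\Lambda^{-5k/3}\frac{\Gamma(\frac{5k+2}3)}{\Gamma(2/3)}\cdot\mathsf c^{2k}(2k-1)!!\,\frac{\Gamma(2/3)}{\Gamma(\frac{2k+2}3)} .\qedhere
\]
\end{proof}

\section{Scaling limits of the magnetization}\label{sec:limits}

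Put $\hat V=V/a_0$ and $\hat M=\vartheta M/m_0$, so that
\begin{equation}\label{eq:const}
\hat M/\hat V^{5/6}=3^{1/3}(16/15)^{1/6}\,M/V^{5/6}.
\end{equation}

\subsection{Triangulations of the disk}

\begin{proof}[Proof of Theorem~\ref{thm:disk}]
Let $\chi_\ell$ be the characteristic function of $(\hat V/\ell^2,\hat M/\ell^{5/3})$ under $\QQ_\ell$, and let $\chi$ be that of $(\hat A,\hat\Phi)$. Put $\mathcal D=\limsup_\ell|\chi_\ell-\chi|$. By \eqref{eq:asympt} and Lemma~\ref{lem:mom}, the means converge and the moments of orders $5/4$ and $3/2$ are bounded. So the $\chi_\ell$ are equicontinuous, and \eqref{eq:taylor} gives
\[
\mathcal D(a,h)\le C\,\mathcal N(a,h),\qquad\mathcal N(a,h)=|a|^{5/4}+|h|^{3/2}.
\]

The pair $(V,M)$ is the sum of the contributions of the children, and these are conditionally independent. By Lemma~\ref{lem:mom}, the conditional $L^1$ norm of the rescaled contribution of the children with $\ell_i\le\eps\ell$ is at most a constant times \eqref{eq:small}. So these children are negligible. The others converge by Lemma~\ref{lem:gen}. Comparing with \eqref{eq:fixed}, we get
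\[
\mathcal D(a,h)\le\E\sum_i\mathcal D\big(a\xi_i^2,\,h\varsigma_i\xi_i^{5/3}\big)\le\varrho\,\mathcal N(a,h)\,\sup(\mathcal D/\mathcal N).
\]
Since $\varrho<1$, we have $\mathcal D=0$. This proves the convergence for $j=0$.

Now iterate the decomposition into children. Mark each hole of the resulting tree by its perimeter, sign, volume and magnetization. The subtrees of the children are conditionally independent, and the last two marks of a hole are the sums of those of its children. By induction on the depth, the rescaled marks on any finite subtree therefore converge jointly to the marks of the tree of Section~\ref{sec:field}. In both trees, the interfaces are the holes whose sign is opposite to that of their parent, and nesting is the ancestor relation.

It remains to check that no long interface is lost. By Doob's inequality for $S^+$ and Lemma~\ref{lem:mom}, a hole of perimeter $j$ contains an interface of perimeter at least $\eps\ell$ with probability at most $C((1+j)/\eps\ell)^{5/2}$. By Lemma~\ref{lem:gen}, and since $\varrho<1$, we can choose a finite subtree such that, with high probability, the sum of $((1+j)/\ell)^{5/2}$ over the holes hanging from it is as small as we wish. So, with high probability, this subtree contains all interfaces of perimeter at least $\eps\ell$. The same holds in the continuum, where the loop lengths are almost surely distinct. The theorem follows.
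\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dob}]
Suppose that the interface has $k$ triangles with two $+$ vertices and $k'$ with two $-$ vertices. Removing it leaves two independent Boltzmann triangulations with opposite boundary spins, of perimeters $p-1+k$ and $q-1+k'$. The probability of $(k,k')$ is proportional to
\[
\binom{k+k'}k2^{-k-k'}\,W_{p-1+k}W_{q-1+k'} .
\]
The product of the last two factors is at most $Cp^{-14/3}(1+(k+k')/p)^{-7/3}$. By \eqref{eq:asympt} and dominated convergence, $(k/p,k'/p)\to(\tau,\tau)$ in law. It remains to apply Theorem~\ref{thm:disk} on each side.
\end{proof}

\subsection{A local limit theorem}

Let $p$ be the density of $a_0\hat A$. By (I3), it has the form $p(x)=\kappa_*x^{-7/3}e^{-c/x}$.

\begin{proposition}\label{prop:llt}
The laws $\pi_x$ have a weakly continuous version. If $\ell\to\infty$ and $n/\ell^2\to x\in(0,\infty)$, then $\ell^2\QQ_\ell(V=n)\to p(x)$, and the law of $\hat M/\hat V^{5/6}$ given $V=n$ converges to $\pi_{x/a_0}$.
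\end{proposition}

\begin{proof}
We show that there is an $\eps>0$ such that
\begin{equation}\label{eq:fourier}
\big|\QQ_\ell[e^{i\theta V+ihM}]\big|\le C(|\theta|\ell^2)^{-2}\qquad\text{for }0<|\theta|\le\pi,\ |h|\le\eps|\theta|^{5/6}.
\end{equation}
Let $k=\lceil|\theta|^{-1/2}\rceil$. For $j\in[k,2k]$ we have $|\QQ_j[e^{i\theta V}]|\le1-2c_1$, with a constant $c_1>0$. For large $k$ this follows from Theorem~\ref{thm:disk}, since $\hat A$ has a density. For bounded $k$ it holds because $V$ takes two consecutive values with positive probability. Since $\QQ_j|M|\le Cj^{5/3}$, we get $|\QQ_j[e^{i\theta V+ihM}]|\le1-c_1$ if $\eps$ is small.

Follow the main hole until its perimeter $\ell_n$ is below $Kk$. Let $N_n$ count the splittings so far whose side hole has perimeter in $[k,2k]$. Each step is of this kind with probability at least $ck^{-4/3}$. By Lemma~\ref{lem:step}, one step multiplies $\ell_n^{-4}(1-c_1)^{N_n}$ on average by at most $1+C\ell_n^{-4/3}-c'k^{-4/3}$. This is at most $1$ if $K$ is large. So the process is a supermartingale, and at the stopping time $\E(1-c_1)^N\le(Kk/\ell)^4$. The holes are conditionally independent, which proves \eqref{eq:fourier}.

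Now write
\[
\ell^2\,\QQ_\ell\big[e^{ih\hat M/\ell^{5/3}};V=n\big]=\frac1{2\pi}\int_{-\pi\ell^2}^{\pi\ell^2}e^{-iun/\ell^2}\,\QQ_\ell\big[e^{iuV/\ell^2+ih\hat M/\ell^{5/3}}\big]\,du .
\]
By \eqref{eq:fourier} and Theorem~\ref{thm:disk}, dominated convergence applies. The limit is a jointly continuous function of $(x,h)$, and it is the density of $\E[e^{ih\hat\Phi};a_0\hat A\in dx]$. Since $p>0$, L\'evy's continuity theorem concludes.
\end{proof}

By continuity, the convergence in Proposition~\ref{prop:large} holds for this version without any exceptional set.

\subsection{Triangulations of the sphere}

\begin{proof}[Proof of Theorem~\ref{thm:sphere}]
By Propositions~\ref{prop:large} and~\ref{prop:qs}, only the discrete convergence remains. Let $\sM_0=(5/432)^{1/6}\sM$.

\emph{Step 1: reduction to a small boundary.} Let $Z^{\rm m}$ and $Z^{\rm b}$ be the measures that the weights induce on $|M|$, for spheres with $n\ge3$ vertices and a monochromatic or bichromatic root edge, respectively. Opening the root edge into a $2$-gon shows that the law of $|M|$ under $\QQ_2(\cdot\mid V=n)$ is proportional to $Z^{\rm m}$. Inserting in addition a loop at the root vertex shows that its law under $\QQ_1(\cdot\mid V=n)$ is proportional to $\nu Z^{\rm m}+Z^{\rm b}$.

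So the law of $|M|$ under $\PP_n$ is an affine combination of these two laws, with coefficients bounded by $\nu$. Since $M$ is symmetric under $\PP_n$, it suffices to fix $\ell_0\in\{1,2\}$ and prove the convergence under $\QQ_{\ell_0}(\cdot\mid V=n)$. From now on, $\E$ refers to $\QQ_{\ell_0}$.

\emph{Step 2: the number of steps at a given scale.} Put
\[
R_n(\ell)=\QQ_\ell\big[e^{-V/n}-1+V/n\big],\qquad e_n(\ell)=1-\QQ_\ell[e^{-V/n}],
\]
and let $D_n(\ell)$ be the mean of $e_n(\ell')e_n(\ell'')$ for one step from $\ell$. Then $R_n(\ell)$ is the mean of $R_n(\ell')+R_n(\ell'')$, plus $D_n(\ell)$. We have $0\le R_n\le f_+/n$. So, by \eqref{eq:rest}, any exploration that leaves some holes unpeeled satisfies
\begin{equation}\label{eq:R}
R_n(\ell_0)=\E\sum_{\text{final holes}}R_n(\ell_i)+\E\sum_{\rm steps}D_n(\ell).
\end{equation}
By \eqref{eq:tail}, $R_n(\ell_0)\sim\kappa_{\ell_0}\Gamma(-4/3)\,n^{-4/3}$.

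For large $k$ and $\ell\in[k,2k]$ we have $D_{k^2}(\ell)\ge ck^{-4/3}$. Indeed, a splitting into two holes of perimeter at least $k/4$ has probability at least $ck^{-4/3}$, and Theorem~\ref{thm:disk} bounds $e_{k^2}$ from below for such holes. By \eqref{eq:R} with $n=k^2$, the expected number of steps at perimeters in $[k,2k]$ is at most $Ck^{-4/3}$. Summing over dyadic scales gives
\begin{equation}\label{eq:green2}
\E\sum_{\text{steps with }\ell<k}\ell^{\theta-4/3}\le Ck^{\theta-8/3}\qquad\text{for }\theta\in\{3,\tfrac{10}3\}.
\end{equation}

\emph{Step 3: freezing the large holes.} Fix $K$ large and then $\eps$ small, and let $k=\lceil\eps\sqrt n\rceil$. Explore the map, but freeze every hole of perimeter at least $k$. Let $\ell_i$ be the perimeters of the frozen holes, and let $S^\pm$ be the final values of the two martingales. By \eqref{eq:incr} and \eqref{eq:green2},
\[
\E(S^+)^{3/2}\le Ck^{1/3},\qquad\E(S^-)^2\le Ck^{2/3}.
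\]
The event $\cG=\{S^+\le Kk^2,\ |S^-|\le Kk^{5/3}\}$ therefore fails with probability at most $CK^{-3/2}k^{-8/3}$. H\"older's inequality gives
\[
\E\Big[\sum_i\ell_i^{8/3};\cG^c\Big]\le C\,\E\big[(S^+)^{4/3};\cG^c\big]\le CK^{-1/6}.
\]

We now estimate the right-hand side of \eqref{eq:R}. Since $e_n\le(f_+/n)^{3/4}$, the bound \eqref{eq:Jtail} gives $D_n(\ell)\le Cn^{-3/2}\ell^{5/3}$. By \eqref{eq:green2}, the steps contribute at most $C\eps^{1/3}n^{-4/3}$. The holes of perimeter $0$ contribute $O(n^{-2})$. Finally, uniformly in $\ell\ge k$,
\[
R_n(\ell)\le\big(\kappa_*\Gamma(-4/3)+o(1)\big)\,(\ell^2/n)^{4/3}.
\]
For bounded $\ell^2/n$, this follows from Theorem~\ref{thm:disk}, uniform integrability and $p(x)\le\kappa_*x^{-7/3}$. For large $\ell^2/n$, it follows from $R_n\le f_+/n$. Altogether,
\begin{equation}\label{eq:mass}
\liminf_{n\to\infty}\ \kappa_*\,\E\Big[\sum_i\ell_i^{8/3};\cG\Big]\ge\kappa_{\ell_0}-C\eps^{1/3}-CK^{-1/6}.
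\end{equation}

\emph{Step 4: one hole carries the volume.} Condition on the exploration, and assume that $\cG$ holds. There are at most $CK$ frozen holes, each of perimeter at most $C\sqrt K\,k$. Let $(V_i,M_i)$ be the contribution of the $i$-th one, and let
\[
E_i=\{V-V_i\le\eps n,\ |M-M_i|\le\eps n^{5/6}\}.
\]
This event is independent of the filling of the $i$-th hole. By Lemma~\ref{lem:mom} and Markov's inequality, it has probability at least $1-C_K\eps^{2/3}$. On $\{V=n\}$, the events $E_i$ are disjoint.

Let $f\ge0$ be bounded and uniformly continuous. On $E_i\cap\{V=n\}$, the ratio $V_i/\ell_i^2$ lies between $c_K\eps^{-2}$ and $\eps^{-2}$. We apply Proposition~\ref{prop:llt} to the $i$-th hole, and then Proposition~\ref{prop:large}. Using \eqref{eq:const} and the symmetry of $\sM$, we obtain
\[
\E\big[f(n^{-5/6}M);\,E_i,\,V=n\ \big|\ \text{exploration}\big]\ge\kappa_*\ell_i^{8/3}n^{-7/3}\big(\E f(\sM_0)-\delta\big).
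\]
Here $\delta$ is deterministic and, for fixed $K$, tends to $0$ as $n\to\infty$ and then $\eps\to0$. Sum over $i$, and use \eqref{eq:mass} and \eqref{eq:tail}. Letting $n\to\infty$, then $\eps\to0$, then $K\to\infty$, we get
\[
\liminf_{n\to\infty}\ \E\big[f(n^{-5/6}M)\mid V=n\big]\ge\E f(\sM_0).
\]
Applying this also to $\sup f-f$ gives the convergence in distribution.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ADH} \'E. A\"id\'ekon, W. Da Silva, X. Hu. The scaling limit of the volume of loop $O(n)$ quadrangulations. arXiv:2402.04827.
\bibitem{AM} M. Albenque, L. M\'enard. Geometric properties of spin clusters in random triangulations coupled with an Ising model. arXiv:2201.11922.
\bibitem{AMS} M. Albenque, L. M\'enard, G. Schaeffer. Local convergence of large random triangulations coupled with an Ising model. \emph{Trans. Amer. Math. Soc.} 374 (2021).
\bibitem{AHS} M. Ang, N. Holden, X. Sun. Integrability of SLE via conformal welding of random surfaces. \emph{Comm. Pure Appl. Math.} 77 (2024).
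\bibitem{ARS} M. Ang, G. Remy, X. Sun. FZZ formula of boundary Liouville CFT via conformal welding. arXiv:2104.09478.
\bibitem{AHS17} J. Aru, Y. Huang, X. Sun. Two perspectives of the 2D unit area quantum sphere and their equivalence. \emph{Comm. Math. Phys.} 356 (2017).
\bibitem{Bef} V. Beffara. The dimension of the SLE curves. \emph{Ann. Probab.} 36 (2008).
\bibitem{BDM} A. Belavin, B. Dubrovin, B. Mukhametzhanov. Minimal Liouville gravity correlation numbers from Douglas string equation. arXiv:1310.5659.
\bibitem{BZ} A. Belavin, Al. Zamolodchikov. Integrals over moduli spaces, ground ring, and four-point function in minimal Liouville gravity. \emph{Theoret. Math. Phys.} 147 (2006).
\bibitem{Bel} V. Belavin. Correlation functions in unitary minimal Liouville gravity and Frobenius manifolds. arXiv:1412.4245.
\bibitem{BK} J. Bertoin, I. Kortchemski. Self-similar scaling limits of Markov chains on the positive integers. \emph{Ann. Appl. Probab.} 26 (2016).
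\bibitem{BBD} G. Borot, J. Bouttier, B. Duplantier. Nesting statistics in the $O(n)$ loop model on random planar maps. \emph{Comm. Math. Phys.} 404 (2023).
\bibitem{BBG} G. Borot, J. Bouttier, E. Guitter. A recursive approach to the $O(n)$ model on random maps via nested loops. arXiv:1106.0153.
\bibitem{BoK} D. Boulatov, V. Kazakov. The Ising model on a random planar lattice: the structure of the phase transition and the exact critical exponents. \emph{Phys. Lett. B} 186 (1987).
\bibitem{BDKS} E. Br\'ezin, M. Douglas, V. Kazakov, S. Shenker. The Ising model coupled to 2D gravity: a nonperturbative analysis. \emph{Phys. Lett. B} 237 (1990).
\bibitem{Budd} T. Budd. The peeling process on random planar maps coupled to an $O(n)$ loop model (with an appendix by L. Chen). arXiv:1809.02012.
\bibitem{CGS} P. Cahen, C. Garban, A. Sep\'ulveda. The critical Ising magnetization field can be reconstructed from its $+/-$ interfaces. arXiv:2610.02064.
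\bibitem{CGN} F. Camia, C. Garban, C. Newman. Planar Ising magnetization field I. \emph{Ann. Probab.} 43 (2015).
\bibitem{CHI} D. Chelkak, C. Hongler, K. Izyurov. Conformal invariance of spin correlations in the planar Ising model. \emph{Ann. of Math.} 181 (2015).
\bibitem{CCM} L. Chen, N. Curien, P. Maillard. The perimeter cascade in critical Boltzmann quadrangulations decorated by an $O(n)$ loop model. arXiv:1702.06916.
\bibitem{CT20} L. Chen, J. Turunen. Critical Ising model on random triangulations of the disk: enumeration and local limits. \emph{Comm. Math. Phys.} 374 (2020).
\bibitem{CT21} L. Chen, J. Turunen. Ising model on random triangulations of the disk: phase transition. arXiv:2003.09343.
\bibitem{Dav} F. David. Conformal field theories coupled to 2-D gravity in the conformal gauge. \emph{Mod. Phys. Lett. A} 3 (1988).
\bibitem{DKRV} F. David, A. Kupiainen, R. Rhodes, V. Vargas. Liouville quantum gravity on the Riemann sphere. \emph{Comm. Math. Phys.} 342 (2016).
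\bibitem{DK} J. Distler, H. Kawai. Conformal field theory and 2D quantum gravity. \emph{Nucl. Phys. B} 321 (1989).
\bibitem{DHL} M. Duits, N. Hayford, S.-Y. Lee. The Ising model coupled to 2D gravity: critical partition function. arXiv:2606.27125.
\bibitem{DMS} B. Duplantier, J. Miller, S. Sheffield. Liouville quantum gravity as a mating of trees. \emph{Ast\'erisque} 427 (2021).
\bibitem{FS} P. Flajolet, R. Sedgewick. \emph{Analytic Combinatorics}. Cambridge University Press, 2009.
\bibitem{GL} M. Goulian, M. Li. Correlation functions in Liouville theory. \emph{Phys. Rev. Lett.} 66 (1991).
\bibitem{HL} N. Holden, M. Lehmkuehler. Liouville quantum gravity weighted by conformal loop ensemble nesting statistics. arXiv:2204.09905.
\bibitem{KPZ} V. Knizhnik, A. Polyakov, A. Zamolodchikov. Fractal structure of 2D quantum gravity. \emph{Mod. Phys. Lett. A} 3 (1988).
\bibitem{MSW17} J. Miller, S. Sheffield, W. Werner. CLE percolations. \emph{Forum Math. Pi} 5 (2017).
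\bibitem{MSW22} J. Miller, S. Sheffield, W. Werner. Simple conformal loop ensembles on Liouville quantum gravity. \emph{Ann. Probab.} 50 (2022).
\bibitem{NR} R. Neininger, L. R\"uschendorf. A general limit theorem for recursive algorithms and combinatorial structures. \emph{Ann. Appl. Probab.} 14 (2004).
\bibitem{New} C. Newman. Gaussian correlation inequalities for ferromagnets. \emph{Z. Wahrsch. Verw. Gebiete} 33 (1975).
\bibitem{OAI} OpenAI. Canonical conformal limits of subcritical FK planar maps; Metric-measure limits of subcritical FK and spanning-tree planar maps. Preprints, github.com/openai/math, 2026.
\bibitem{RV} R. Rhodes, V. Vargas. Lecture notes on Gaussian multiplicative chaos and Liouville quantum gravity. arXiv:1602.07323.
\bibitem{RVtail} R. Rhodes, V. Vargas. The tail expansion of Gaussian multiplicative chaos and the Liouville reflection coefficient. \emph{Ann. Probab.} 47 (2019).
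\bibitem{SW} S. Sheffield, M. Wang. Field-measure correspondence in Liouville quantum gravity almost surely commutes with all conformal maps simultaneously. arXiv:1605.06171.
\bibitem{Tur} J. Turunen. Interfaces in the vertex-decorated Ising model on random triangulations of the disk. arXiv:2003.11012.
\end{thebibliography}

\end{document}
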